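\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor={blue}]{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Separatrices and entropy of the Standard Map]{Transverse separatrices and sharp entropy asymptotics for the Standard Map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every parameter $\mu>0$ the standard map has exactly two primary homoclinic orbits, and that both are transverse.

We also determine the size of the topological entropy at both ends of the parameter range. As $\mu\to0$ it equals
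\[
\frac{\mu}{\pi^2}\Big(\log\frac1\mu-\log\log\frac1\mu+\log 4\pi^2+o(1)\Big),
\]
and for every $\mu>0$ its exponential differs from $2\mu/\pi$ by at most $20$.

Transversality comes from the Schwarz lemma, applied to a map built from the complex unstable manifold. The upper bound for small $\mu$ depends on an area estimate for the solutions of a holomorphic recurrence.
\end{abstract}

\maketitle
\parskip +4pt
\tableofcontents

\section{Introduction}

\subsection{Statement of results}
We write the standard map on the torus $(\R/2\pi\Z)^2$ as
\[
f_\mu(x,y)=(x+y+\mu\sin x,\;y+\mu\sin x).
\]
Dividing both coordinates by $2\pi$ gives the form used in \cite{Ol}, with the same $\mu$. The translation $x\mapsto x+\pi$ changes the sign of $\mu$, so we take $\mu>0$. Orbits of the lift to the plane are the solutions of
\begin{equation}\label{rec}
x_{n+1}-2x_n+x_{n-1}=\mu\sin x_n,\qquad y_n=x_n-x_{n-1}.
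\end{equation}
The point $p=(0,0)$ is a saddle. A \emph{primary homoclinic orbit} is a strictly increasing solution of \eqref{rec} with limits $0$ and $2\pi$, taken up to a shift of the index.

Oliveira \cite{Ol} proved that for $\mu\ne4$ the four branches of $p$ have topologically transverse homoclinic points, and deduced that $\htop(f_\mu)>0$. His argument does not say where the branches cross, whether the angle is nonzero, or how large the entropy is. Our main result addresses these three questions. Let $W$ be the Lambert function, defined by $W(x)e^{W(x)}=x$.

\textbf{Theorem}
\textit{The standard map has the following properties.}
\begin{enumerate}
\item \textit{For every $\mu>0$ there are exactly two primary homoclinic orbits, and both are transverse. Each unstable branch of $p$ has a transverse intersection with each stable branch.}
\item \textit{As $\mu\to0$,}
\[
\htop(f_\mu)=\frac{\mu}{\pi^2}\Big(W\Big(\frac{4\pi^2}{\mu}\Big)+O\Big(\mu^{1/4}\log\frac1\mu\Big)\Big).
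\]
\item \textit{For every $\mu>0$ we have $\htop(f_\mu)>0$ and}
\[
\frac{2\mu}{\pi}-12\le e^{\htop(f_\mu)}\le\frac{2\mu}{\pi}+20 .
\]
\end{enumerate}

Item (1) is Theorem \ref{transverse}, and items (2) and (3) are Theorem \ref{entropy}. The expansion in the abstract follows from $W(x)=\log x-\log\log x+o(1)$. We also obtain the order of the entropy on the whole parameter range (Corollary \ref{whole}):
\[
\htop(f_\mu)\asymp\log(1+\mu)\,\log(2+1/\mu),\qquad 0<\mu<\infty .
\]

Section 2 contains the results that we quote and a counting lemma for holomorphic recurrences.

Section 3 proves item (1). The splitting angle is exponentially small as $\mu\to0$, and we never estimate it. We show instead that one inequality along the line $\re x=\pi$ produces a holomorphic self map of a domain. The Schwarz lemma then makes the inequality strict. Hence the parameters for which it holds form an open and closed set.

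Section 4 constructs the separatrix map for small $\mu$. It shows that all periodic orbits that are unstable enough to matter lie in an exponentially thin layer around the separatrices.

Section 5 counts the orbits in this layer. The origin of the formula is easy to describe. Successive passages along a separatrix are at least about $N=\pi^2/\mu$ iterates apart. Every larger delay can occur in four ways, since there are two separatrices with two homoclinic orbits on each. So the entropy $\chi$ should solve $4\sum_{n\ge N}e^{-\chi n}=1$, that is, $\chi N\approx W(4N)$. The difficulty is the upper bound, because no uniform hyperbolicity is available in the outer part of the layer.

\subsection{Notation}
We write $f=f_\mu$ and define $h>0$ by $\mu=4\sinh^2(h/2)$, so that the eigenvalues at $p$ are $e^{\pm h}$. The map $f$ commutes with $z\mapsto-z$. The \emph{exponent} of a periodic orbit is its largest Lyapunov exponent. The open unit disc of $\C$ is $\D$.

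The letter $C$ and the symbols $O$ and $\asymp$ refer to constants independent of $h$. In Section 4 and Subsections 5.1--5.3, $h$ is small and $\lambda=\log(1/h)$.

\subsection{A note on earlier work}
Homoclinic points of $p$ for $\mu\neq4$ were obtained by Oliveira and Contreras \cite{OC}. Positivity of the entropy is already known for every $\mu>0$, including $\mu=4$. It follows from the criteria of Angenent \cite{An} and Boyland and Hall \cite{BH}, together with the absence of saddle connections \cite{Us}; see Slijep\v{c}evi\'c \cite{Sl1}. That paper also gives a quantitative lower bound, which is of order $\mu$ for small $\mu$ when combined with \cite{Ge}. We know of no earlier determination of the order of $\htop(f_\mu)$ as $\mu\to0$.

Transversality of the primary orbits was known for small $\mu$, by Gelfreich's proof \cite{Ge} of Lazutkin's formula, and for large $\mu$, from the anti-integrable limit \cite{AA}. A recent extension of the first result to other families is \cite{BGM}. For analytic maps a topological crossing yields some transverse homoclinic points nearby (see \cite{CR}), but this says nothing about the primary orbits. We have found no earlier result on them that covers all parameters.

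For large $\mu$, the lower bound $\log\mu-O(1)$ is in Knill \cite{Kn}, and horseshoes with about $2\mu/\pi$ symbols appear in Duarte \cite{Du}. Item (3) is elementary and is included to complete the picture. Positive \emph{metric} entropy for large $\mu$ is the subject of the recent preprints \cite{OA,Sl2}. We do not prove anything about metric entropy. To our knowledge its positivity for all $\mu>0$ remains open.

Several of our tools are classical. The uniform normal form and the Fourier estimates of Section 4 follow Fontich and Sim\'o \cite{FS}. For the separatrix map and the invariant curves that bound the layer, see Chirikov \cite{Ch} and Treschev \cite{Tr}. Bounding entropy by the area of a complex graph is Gromov's idea \cite{Gr}. A loss that is logarithmic in the expansion, as in Proposition \ref{count}, is familiar from Yomdin's work on analytic maps \cite{Yo}.

\section{Preliminaries}

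\subsection{Theorems of Katok, Moser and Gelfreich}
A \emph{horseshoe} is a transitive, locally maximal, hyperbolic Cantor set. The following is in \cite{Ka} and in the Supplement of \cite{KH}.

\begin{Proposition}[Katok]\label{katok}
If a $C^2$ diffeomorphism $f$ of a compact surface has positive topological entropy, then $\htop(f)$ is the supremum of the entropies of its horseshoes. In particular $\htop(f)\le\limsup\frac1n\log\#\operatorname{Fix}f^n$.
\end{Proposition}

\begin{Corollary}\label{arc}
Let $0<\chi<\htop(f)$ and let $p$ be a fixed point. There are a horseshoe $\Lambda$ with $p\notin\Lambda$, a periodic orbit in $\Lambda$ with exponent larger than $\chi$, and $\epsilon>0$ with the following property. If $z$ is a point of this orbit and $\gamma$ is an arc of $W^u(z)$ around $z$, then for all large $n$ the set $\gamma\cap\Lambda$ contains an $(n,\epsilon)$-separated set with at least $e^{\chi n}$ points.
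\end{Corollary}

\begin{proof}
Take a horseshoe with entropy larger than $\chi$. It is conjugate to a subshift of finite type. Forbidding one long word and passing to a transitive component removes $p$, with an arbitrarily small loss of entropy. By Ruelle's inequality the measure of maximal entropy has exponent larger than $\chi$, and so do the periodic measures close to it. Finally, by transitivity, every admissible word is realized by a point of $\gamma\cap\Lambda$ after a bounded delay.
\end{proof}

Next is the analytic twist theorem \cite[\S32]{SM}.

\begin{Proposition}[Moser]\label{moser}
There is $\epsilon_0>0$ with the following property. Let $I_*\in\R$, and let $\phi_1,\phi_2$ be holomorphic on $|\im\theta|<1$, $|I-I_*|<2$, real for real arguments, $1$-periodic in $\theta$ and bounded by $\epsilon_0$. Suppose that every essential closed curve of the real annulus meets its image under $(\theta,I)\mapsto(\theta+I+\phi_1,I+\phi_2)$. Then this map has an invariant graph over the circle in $|I-I_*|<1$.
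\end{Proposition}

The involution $R(x,y)=(2\pi-x,y+\mu\sin x)$ reverses the area form and conjugates $f$ to $f^{-1}$. Let $\gamma^u(t)$ parametrize the unstable branch that leaves $p$ into $x>0$. We require that $\gamma^u$ be analytic in $e^t$, that $f\gamma^u(t)=\gamma^u(t+h)$, and that $\gamma^u(0)$ be the first intersection with $x=\pi$. Put $\gamma^s(t)=R\gamma^u(-t)$ and $\omega=|\det(\dot\gamma^u(0),\dot\gamma^s(0))|$.

\begin{Proposition}[Gelfreich \cite{Ge}]\label{gelfreich}
As $h\to0$ we have $\omega\sim4\pi\omega_0h^{-2}e^{-\pi^2/h}$, where $\omega_0=1118.82\ldots$
\end{Proposition}

We only use that $\log(1/\omega)=\pi^2/h+O(\log(1/h))$.

\subsection{Counting the solutions of a holomorphic recurrence}
The point of the next result is that an expansion by $e^{\ell}$ costs only a factor $C\ell$. No hyperbolicity is assumed.

\begin{Proposition}\label{count}
For $1\le i\le k$ let $\Psi_i:\D^3\to\C$ be holomorphic, with $|\Psi_i|\le2$ and $|\partial_3\Psi_i|\ge e^{-\ell_i}$, where $\ell_i\ge1$. Put $z_{-1}=0$ and
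\[
V_k=\{(z_0,\dots,z_k)\in\D^{k+1}:\Psi_i(z_{i-2},z_{i-1},z_i)=0\text{ for }1\le i\le k\}.
\]
Let $0<\epsilon\le1/2$. A subset of $V_k\cap\{\max|z_i|\le1/4\}$ whose points are at mutual Euclidean distance at least $\epsilon$ has at most $4\epsilon^{-2}\prod_{i=1}^k(C\ell_i)$ elements, where $C$ is an absolute constant.
\end{Proposition}

\begin{proof}
The set $V_k$ is a closed complex curve in $\D^{k+1}$, smooth, with local coordinate $z_0$. Let $B=\{|z|<3/4\}$. Fix a smooth $\psi:\C\to[0,1]$ with support in $B$ and equal to $1$ on $|z|\le1/2$. Let $dA$ be area in the coordinate $z_0$, and put
\[
q_j=\Big|\frac{dz_j}{dz_0}\Big|\prod_{0\le i<j}\psi(z_i),\qquad
a_{j,k}=\int_{V_k\cap B^{k+1}}q_j^2\,dA,\qquad
J_k=\sum_{j=0}^ka_{j,k}^{1/2}.
\]
We claim that $J_k^2\le C\ell_kJ_{k-1}^2$.

Fix a point of $V_{k-1}$ and let $\phi=\Psi_k(z_{k-2},z_{k-1},\cdot)$. Then $|\phi|\le2$, and by Cauchy's estimate $|\phi|\ge e^{-\ell_k}/2$ somewhere on $|z|=1/2$. The Poisson--Jensen formula shows that
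\begin{equation}\label{jensen}
\#\{z\in B:\phi(z)=0\}\le C\ell_k,\qquad\int_B\big|\log|\phi|\big|\le C\ell_k .
\end{equation}
The first bound gives $a_{j,k}\le C\ell_k\,a_{j,k-1}$ for $j<k$.

To estimate $a_{k,k}$, let $\Xi=\prod_{0\le i<k}\psi(z_i)^2$. It has compact support in $V_{k-1}\cap B^k$. By a change of variables, $a_{k,k}$ is the integral over $z\in B$ of the sum of $\Xi$ over the zeros in $V_{k-1}$ of $\Psi_k(z_{k-2},z_{k-1},z)$. For all but countably many $z$ this function vanishes identically on no component of $V_{k-1}$. The sum is then at most
\[
\frac1{2\pi}\int_{V_{k-1}}\log|\Psi_k(z_{k-2},z_{k-1},z)|\;\Delta\Xi\;dA ,
\]
by the Poincar\'e--Lelong formula. Fubini's theorem and \eqref{jensen} give $a_{k,k}\le C\ell_k\int|\Delta\Xi|\,dA$.

The $z_j$ are holomorphic functions of $z_0$. So in $\Delta\Xi$ the term in which the factors $i$ and $j$ are differentiated is at most
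\[
C\Big(\Big|\frac{dz_i}{dz_0}\Big|\prod_{l\ne i}\psi(z_l)\Big)\Big(\Big|\frac{dz_j}{dz_0}\Big|\prod_{l\ne j}\psi(z_l)\Big)\le Cq_iq_j,
\]
and this includes the case $i=j$. Thus $|\Delta\Xi|\le C(\sum_{j<k}q_j)^2$, and Minkowski's inequality gives $a_{k,k}\le C\ell_kJ_{k-1}^2$. This proves the claim.

Since $J_0^2\le\pi$, the area of $V_k\cap\{\max|z_i|\le1/2\}$ is at most $\sum_ja_{j,k}\le\pi\prod(C\ell_i)$. The balls of radius $\epsilon/2$ around the given points are disjoint. By Lelong's inequality, which does not depend on the dimension, each contains a piece of $V_k$ of area at least $\pi\epsilon^2/4$.
\end{proof}

\section{The primary homoclinic orbits are always transverse}

In this section $\mu>0$ is arbitrary, and we prove the following.

\begin{Theorem}\label{transverse}
There are exactly two primary homoclinic orbits. Suitably indexed, one satisfies $x_{-n}=2\pi-x_n$ and the other $x_{1-n}=2\pi-x_n$. Both are transverse. Each unstable branch of $p$ has a transverse intersection with each stable branch.
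\end{Theorem}

\subsection{The unstable manifold is a graph over a complex strip}
Put $F(x)=2x+\mu\sin x$ and
\[
\Sigma=\{|\re x|<\pi\},\qquad Q=\{0<\re x<\pi,\ \im x>0\},\qquad\ell=\pi+i\R .
\]
We use the formulas
\begin{equation}\label{F}
\re F(a+ib)=2a+\mu\sin a\cosh b,\qquad\im F'(a+ib)=-\mu\sin a\sinh b .
\end{equation}

\begin{Lemma}\label{graph}
There are $m\in(0,\pi)$ and an odd injective holomorphic map $g$ from $\Sigma'=\{|\re x|<2\pi-m\}$ to $\Sigma$, real on the real axis, with $g(\pi)=m$ and the following properties. Here $G=F-g$.
\begin{enumerate}
\item For $w\in\Sigma'$, the point $g(w)$ is the only solution in $\Sigma$ of $G(x)=w$.
\item If $w\in\Sigma'$ is in the open first quadrant, then $g(w)\in Q$ and $\im g'(w)>0$.
\item The iterates $g^n$ tend to $0$, and the real graph $x_{-1}=g(x_0)$ is an arc of $W^u(p)$ around $p$.
\item $G$ is injective on $Q$ and proper on $\overline\Sigma$.
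\item $g(x)$ and $g'(x)$ are continuous functions of $(\mu,x)\in(0,\infty)\times\ell$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\mathcal G$ be the set of odd holomorphic maps $g:\Sigma\to\Sigma$, real on the real axis, with $\im g'\ge0$ on $Q$. It is convex, and compact for locally uniform convergence. By the Schwarz--Pick lemma its elements grow at most linearly on each narrower strip.

\textbf{Claim.} \textit{If $g\in\mathcal G$ and $|\re g|\le m\le\pi$, then $F-g$ takes each value $w$ with $|\re w|<2\pi-m$ exactly once in $\Sigma$, counting multiplicity.}

Consider the rectangle $|\re x|\le a$, $|\im x|\le b$, with $a<\pi$ close to $\pi$ and then $b$ large. On the vertical sides $|\re F|\ge2a>|\re(g+w)|$. On the horizontal sides $|F|>|g+w|$. So $F-s(g+w)$ has no zeros on the boundary for $0\le s\le1$, and $F-g-w$ has as many zeros inside as $F$. By \eqref{F} the zeros of $F$ in $\Sigma$ are imaginary, and $F(ib)=i(2b+\mu\sinh b)$. So $F$ has only a simple zero at $0$. This proves the claim.

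Let $\tilde g$ be the inverse of $F-g$ given by the claim. It is injective, it commutes with the reflections in both axes, and $\tilde g'(0)=1/(2+\mu-g'(0))>0$. Hence it maps the first quadrant into $Q$. On $Q$ we have $\im(F'-g')<0$ by \eqref{F}, so $\im\tilde g'>0$ in the first quadrant.

With $m=\pi$ this defines a map $g\mapsto\tilde g$ of $\mathcal G$ into itself. It is continuous, because the identity $(F-g)\circ\tilde g=\mathrm{id}$ passes to limits. Let $g$ be a fixed point, given by the Schauder--Tychonoff theorem. Then $g'(0)+1/g'(0)=2+\mu$ and $|g'(0)|\le1$. So $g'(0)=e^{-h}$ and $g^n\to0$. The identity $F(g(x))-g^2(x)=x$ says that $x_{-n}=g^n(x_0)$ solves \eqref{rec}. Thus near $0$ the graph of $g$ is the local unstable manifold, and the fixed point is unique.

On $(0,\pi)$ the map $g$ is increasing and $d(a)=a-g(a)$ is positive. Moreover $d(a)=d(g(a))+\mu\sin g(a)>d(g(a))$. Every $a\in(1,\pi)$ has an iterate in $[g(1),1]$, so $d$ is bounded below on $(1,\pi)$ by a positive number. Hence $m=\lim_{a\uparrow\pi}g(a)<\pi$. On $Q$ the function $\re g(a+ib)$ is positive and decreasing in $b$, so $|\re g|\le m$ on $\Sigma$. The claim now extends $g$ to $\Sigma'$, and (1), (2), (3) hold.

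The set $Q$ is convex and $\im G'<0$ on it, so $G$ is injective there. It is proper on $\overline\Sigma$ because $g$ grows at most linearly there. This is (4).

By compactness of $\mathcal G$ and uniqueness of the fixed point, $g|_\Sigma$ and $G|_\Sigma$ depend continuously on $\mu$. Near a point of $\ell$ the map $g$ is a local inverse of $G|_\Sigma$, and (5) follows from (1).
\end{proof}

\subsection{Homoclinic orbits are periodic points of a holomorphic map}
Write $g(\pi+ib)=\alpha(b)+i\beta(b)$. By Lemma \ref{graph}, for $b>0$ both $\alpha$ and $\beta$ are positive and $\alpha'=-\im g'<0$. Also $\alpha(0)=m$, and $\beta(b)\to\infty$ as $b\to\infty$ because $G(g(\pi+ib))=\pi+ib$. Define the odd function
\[
\rho(b)=2\beta(b)-2b+\mu\sinh b .
\]
Then
\begin{equation}\label{Gl}
G(\pi+ib)=2\pi-\alpha(b)+i\big(\beta(b)-\rho(b)\big).
\end{equation}

The curve $g(\ell)=\{x\in\Sigma:\re G=\pi\}$ divides $\Sigma$ into two simply connected domains. The one on the right is
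\[
D=\{x\in\Sigma:\re G(x)>\pi\}.
\]
It lies in $\re x>0$, it contains the strip $m<\re x<\pi$, and $D\cap\R=(m,\pi)$. Since $\alpha$ is strictly monotone, the upper half of $g(\ell)$ is a graph over a real interval. Therefore the upper half of $D$ is connected, and
\begin{equation}\label{seg}
\alpha(b)+ic\notin D\qquad\text{if }b\ge0\text{ and }|c|\le\beta(b).
\end{equation}

\begin{Lemma}\label{selfmap}
Suppose that $\rho\ge0$ on $[0,\infty)$. Then $T(x)=g(2\pi-x)$ extends from the strip $m<\re x<\pi$ to a holomorphic map $T:D\to D$. It has a fixed point $x_*\in(m,\pi)$ with $|T'(x_*)|<1$, and all its orbits converge to $x_*$.
\end{Lemma}

\begin{proof}
Let $D^*=2\pi-D$ and let $D^*_+$ be its open upper half. We first show that $G(\partial Q)$ misses $D^*_+$. The map $G$ preserves both axes, which takes care of two sides of $Q$. If $G(\pi+ib)\in D^*_+$ with $b\ge0$, then by \eqref{Gl} the point $\alpha+i(\beta-\rho)$ lies in $D$, with $0<\beta-\rho\le\beta$. This contradicts \eqref{seg}.

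The set $G(Q)$ is open and $G(\overline Q)$ is closed. So $G(Q)\cap D^*_+$ is open and closed in $D^*_+$, and it contains $D^*_+\cap\Sigma'$. Hence $D^*_+\subset G(Q)$. The inverse of $G|_Q$ extends $g$ to $D^*_+$. Since $D^*\cap\R\subset\Sigma'$, reflection extends $g$ to all of $D^*$. The extension satisfies $G\circ g=\mathrm{id}$, so it has values in $D$. This defines $T$.

The function $G(x)+x-2\pi$ equals $m-\pi$ at $x=m$ and $\pi-m$ at $x=\pi$. A zero $x_*$ between these points is fixed by $T$. The map $T$ is not onto, because $\re G<2\pi$ on $T(D)$, whereas $\re G(\pi/2+ib)\to+\infty$. The Schwarz lemma gives the remaining assertions.
\end{proof}

\begin{Lemma}\label{strict}
If $\rho\ge0$ on $[0,\infty)$, then $\rho>0$ on $(0,\infty)$ and $\rho'(0)>0$.
\end{Lemma}

\begin{proof}
Otherwise $\rho(b)=\rho'(b)=0$ for some $b\ge0$. Put $z=\pi+ib$. The function
\[
S(x)=G(x)+g(2\pi-x)-2\pi
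\]
is holomorphic near $\ell$, and $S(\pi+ic)=-i\rho(c)$ by \eqref{Gl}. So $S$ has a multiple zero at $z$. In particular $G'(z)=g'(2\pi-z)\ne0$.

Let $x=z-\epsilon$ with $\epsilon>0$ small. Then $2\pi-T(x)=G(x)-S(x)=G(x)+O(\epsilon^2)$. So there is $x'=x+O(\epsilon^2)$ in $\Sigma$ with $G(x')=2\pi-T(x)$. We claim that $x'=T^2(x)$. If $b>0$, this holds because $x'\in Q$, $2\pi-T(x)\in D^*_+$ and $G$ is injective on $Q$. If $b=0$, it holds by Lemma \ref{graph}(1), because $2\pi-T(x)\in(\pi,2\pi-m)$.

The disc of radius $\epsilon$ around $x$ lies in $D$. Thus the hyperbolic distance in $D$ from $x$ to $T^2(x)$ tends to $0$, while $x$ tends to $\partial D$.

This is impossible. Conjugate $T^2$ to $\phi:\D\to\D$ with $\phi(0)=0$ and $k=|\phi'(0)|<1$. The Schwarz--Pick lemma, applied to $\phi(\zeta)/\zeta$, gives $|\phi(\zeta)|\le|\zeta|(|\zeta|+k)/(1+k|\zeta|)$. Hence
\[
\liminf_{|\zeta|\to1}\frac{1-|\phi(\zeta)|}{1-|\zeta|}\ge\frac2{1+k}>1,
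\]
so points near the boundary are moved by a definite hyperbolic distance.
\end{proof}

\begin{Proposition}\label{all}
For every $\mu>0$ we have $\rho>0$ on $(0,\infty)$ and $\rho'(0)>0$.
\end{Proposition}

\begin{proof}
Consider the set of $\mu>0$ for which $\rho\ge0$ on $[0,\infty)$. It contains $[2,\infty)$, because $\rho(b)\ge\mu\sinh b-2b$. It is closed by Lemma \ref{graph}(5).

It is also open. Let $\mu_0$ belong to it. There is $b_0$ such that $\mu\sinh b>2b$ for $b\ge b_0$ and $\mu\ge\mu_0/2$. The function $\rho(b)/b=\int_0^1\rho'(sb)\,ds$ is continuous in $(\mu,b)$. By Lemma \ref{strict} it is positive on $\{\mu_0\}\times[0,b_0]$, so it stays positive on $[0,b_0]$ for $\mu$ near $\mu_0$.

Hence the set is $(0,\infty)$, and Lemma \ref{strict} applies to every $\mu$.
\end{proof}

\subsection{Proof of Theorem \ref{transverse}}
Index a primary homoclinic orbit so that $x_0\le\pi<x_1$, and put $x'=2\pi-x_1$. For very negative $n$ the orbit is on the local unstable manifold, so $x_{n-1}=g(x_n)$. By \eqref{rec} and Lemma \ref{graph}(1), this relation propagates up to $n=0$. Hence $G(x_0)=x_1$. The same argument applies to the solution $2\pi-x_{1-n}$. We obtain
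\begin{equation}\label{two}
G(x_0)=2\pi-x',\qquad G(x')=2\pi-x_0 .
\end{equation}
If $x_0=\pi$, then $x'=m$. If $x_0<\pi$, then $x_0$ and $x'$ lie in $D\cap\R=(m,\pi)$, and \eqref{two} says that $T$ exchanges them. By Lemma \ref{selfmap}, $x_0=x'=x_*$.

Conversely, both $(\pi,m)$ and $(x_*,x_*)$ solve \eqref{two}. In each case the formulas $x_{-n}=g^n(x_0)$ and $x_{1+n}=2\pi-g^n(x')$, for $n\ge0$, define a primary homoclinic orbit with the stated symmetry.

In the coordinates $(x_0,x_1)$, the unstable manifold is locally the curve $(x,G(x))$ and the stable manifold is the curve $(2\pi-G(x),2\pi-x)$. They are transverse at our point if and only if $G'(x_0)G'(x')\ne1$. For the first orbit,
\[
1-G'(\pi)G'(m)=\frac{g'(\pi)-G'(\pi)}{g'(\pi)}=\frac{2g'(\pi)-2+\mu}{g'(\pi)}=\frac{\rho'(0)}{g'(\pi)}\ne0 .
\]
For the second, $G'(x_*)^2=|T'(x_*)|^{-2}>1$.

So one unstable branch crosses one stable branch transversely. The symmetry $z\mapsto-z$ gives the same for the other two branches. By the inclination lemma each unstable branch accumulates in the $C^1$ sense on every compact arc of $W^u(p)$. Therefore it crosses both stable branches transversely. \qed

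\section{The separatrix map for small parameters}

From now on $h$ is small and we use the coordinates $(x,Y)$, where $Y=y/h$. Then $f$ is an automorphism of $\C^2$, and $f=\mathrm{id}+h(Y,\sin x)+O(h^2)$ locally uniformly. By the convergence of Euler's method, orbit segments of length $O(1/h)$ converge to solutions of $\ddot x=\sin x$, real or complex, as long as these solutions exist. The energy of this pendulum is
\[
P=Y^2/2+\cos x-1 .
\]
On the torus we evaluate $P$ at the representative with $|y|\le\pi$.

\subsection{Time and energy coordinates}
We need Moser's normal form at the saddle, uniformly in $h$ (compare \cite{FS}). For our equation it has a short proof.

\begin{Lemma}\label{nf}
There is $r>0$ such that for $0\le h\le1$ there are real power series $X(u,v)=4(u+v)+\cdots$ and $\Omega(w)=1+\cdots$ with the following properties. They converge for $|u|,|v|\le r$ and $|w|\le r^2$, and depend continuously on $h$ in the uniform norm. The series $X$ is odd and symmetric. With $\mathcal N(u,v)=(e^{h\Omega(uv)}u,e^{-h\Omega(uv)}v)$ we have
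\[
X\circ\mathcal N-2X+X\circ\mathcal N^{-1}=\mu\sin X
\]
if $h>0$, and $\Omega^2(u\partial_u-v\partial_v)^2X=\sin X$ if $h=0$.
\end{Lemma}

\begin{proof}
We work in the Banach algebra with norm $\|\sum c_{ij}u^iv^j\|=\sum|c_{ij}|r^{i+j}$. An odd symmetric series $Z$ has a unique expansion $\sum Z_k(uv)(u^k+v^k)$ over odd $k\ge1$, and $\|Z\|=\sum2r^k\|Z_k\|$. We look for $X=4(u+v)+Z$ with $Z_1=0$ and $\|Z\|\le r$. Put $N=\sin X-X$ and
\[
m_k(\zeta)=\frac{\sinh^2(kh\zeta/2)}{\sinh^2(h/2)},
\]
with $m_k(\zeta)=k^2\zeta^2$ for $h=0$. The equation becomes
\[
m_1(\Omega)=1+N_1/4,\qquad Z_k=\frac{N_k}{m_k(\Omega)-1}\quad(k\ge3).
\]
We have $\|N\|\le Cr^3$ and $\|N_1\|\le Cr^2$. As functions of $Z$, they have Lipschitz constants $Cr^2$ and $Cr$. The function $m_1$ fixes $1$ and is invertible near $1$, uniformly in $h$. So the first equation defines $\Omega$, with $\Omega(0)=1$, $\|\Omega-1\|\le Cr^2$ and Lipschitz constant $Cr$.

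For $|\zeta-1|\le1/2$ and $k\ge3$ we have $|\sinh(kh\zeta/2)|\ge\sinh(kh/4)\ge\frac k2\sinh(h/2)$. Hence $|m_k(\zeta)-1|^{-1}\le8/k^2$. By Cauchy's estimates, $(m_k(\Omega)-1)^{-1}$ has norm and Lipschitz constant $O(k^{-2})$ on $\|\Omega-1\|\le1/4$. For small $r$ the equations for the $Z_k$ therefore define a contraction of the ball $\|Z\|\le r$. It is uniform in $h$ and depends continuously on $h$.
\end{proof}

Let $K_h=(X,(X-X\circ\mathcal N^{-1})/h)$. Then $fK_h=K_h\mathcal N$, and $K_h$ converges to $K_0=(X,\Omega(uX_u-vX_v))$. On a fixed small bidisc these maps are diffeomorphisms. The Jacobian $J$ of $K_h$ is invariant under $\mathcal N$. Expanding it in powers of $u$ and $v$ with coefficients depending on $w=uv$ shows that it is a function of $w$. Also $J(0)\to-32$. Put
\begin{equation}\label{Phi}
E=\int_0^wJ\Omega\,dw,\qquad\Phi(t,E)=K_h\big(e^{\Omega(w)t},\,we^{-\Omega(w)t}\big).
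\end{equation}
Then $\Phi^*(dx\wedge dY)=dt\wedge dE$ and
\begin{equation}\label{shift}
f\Phi(t,E)=\Phi(t+h,E).
\end{equation}
We use \eqref{shift} to extend $\Phi$ holomorphically to $|\im t|<2$ and small $|E|$.

For $h=0$, formula \eqref{Phi} gives a solution $\Phi_0(\cdot,E)$ of the pendulum. Its energy is $E$, because $\Phi_0$ is symplectic and $\Phi_0(t,0)=(4\arctan e^t,2/\cosh t)$. This last curve is holomorphic and injective on $|\im t|<\pi/2$. Hence $\Phi\to\Phi_0$ uniformly for $t$ in any given compact subset of this strip and $E$ in a small enough disc.

\subsection{The gluing map is almost a sine}
Let $\iota(t,E)=(-t,E)$ and $\Phi^s=R\Phi\iota$. This map is also symplectic and satisfies \eqref{shift}. For $h=0$ it coincides with $\Phi_0$ on $E=0$. Consequently there is $\eta_0>0$ such that, for small $h$,
\[
\Gamma(t,E)=(\Phi^s)^{-1}\Phi(t,E)=\big(t+a(t,E),\,E+b(t,E)\big)
\]
is holomorphic near $|\re t|\le1$, $|\im t|\le3/2$, $|E|\le\eta_0$, with $|a|,|b|\le1$. By \eqref{shift}, $a$ and $b$ extend as $h$-periodic functions of $t$, and $\Phi=\Phi^s\Gamma$ on the whole strip. Let $a_0(E)$ be the mean of $a$, and put $\kappa=e^{-3\pi/h}$.

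\begin{Lemma}\label{glue}
There are $t_*\in\R$ and $\delta>0$, with $\log(1/\delta)=\pi^2/h+O(\lambda)$, such that the following hold for $|E|\le\eta_0$.
\begin{enumerate}
\item If $|\im t|\le5/4$, then $|a-a_0|+|b|=O(e^{-\pi/(2h)})$.
\item If $|\im t|\le2h$, then $a-a_0=O(\kappa)$ and
\[
b(t,E)=\delta\sin\frac{2\pi(t-t_*)}h+O(\kappa|E|+h^2\delta).
\]
\end{enumerate}
Moreover $\Gamma$ is exact symplectic on the real cylinder $t\in\R/h\Z$.
\end{Lemma}

\begin{proof}
The map $\iota\Gamma=\Phi^{-1}R\Phi$ is an involution, so $\Gamma^{-1}=\iota\Gamma\iota$. The flux $\oint_{\Gamma c}E\,dt-\oint_cE\,dt$ across a positively oriented essential loop $c$ changes sign when $\Gamma$ is inverted. It is unchanged when $\Gamma$ is conjugated by $\iota$. So it is zero, and $\Gamma$ is exact. In particular $\int_0^hb\,(1+\partial_ta)\,dt=0$, for real and hence for complex $E$.

Shifting the contour to $\im t=\pm3/2$ shows that the $k$-th Fourier coefficients of $a$ and $b$ are at most $\kappa^{|k|}$. By the last identity, the mean of $b$ is $O(\kappa^2/h)$. This gives (1) and the bound on $a-a_0$ in (2). The coefficients of $b$ with $k=\pm1$ differ from their values at $E=0$ by $O(\kappa|E|)$. So for some $\delta\ge0$ and $t_*$,
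\[
b=\delta\sin\frac{2\pi(t-t_*)}h+O(\kappa|E|+\kappa^2/h),\qquad|\im t|\le2h .
\]

Let $\Phi(t_\pi,0)$ be the first point of the unstable branch on $x=\pi$, so that $t_\pi\to0$. This point is fixed by $R$. Hence $\Gamma(t_\pi,0)=(-t_\pi,0)$ and $b(t_\pi,0)=0$. Differentiating $\Phi=\Phi^s\Gamma$ and using $y=hY$, we find $h|\partial_tb(t_\pi,0)|=\omega$. These two identities and Cauchy's estimate give $2\pi\delta=\omega+O(\kappa^2/h)$. Since $6\pi>\pi^2$, Proposition \ref{gelfreich} gives the size of $\delta$ and shows that $\kappa^2/h=O(h^2\delta)$.
\end{proof}

For real $E\ne0$ let $\sigma=\operatorname{sign}E=-\operatorname{sign}w$ and $\tau(E)=\log(1/|w|)/\Omega(w)$. Since $X$ is odd and symmetric,
\[
X(e^{-\Omega t},we^{\Omega t})=-\sigma X(e^{\Omega(t-\tau)},we^{-\Omega(t-\tau)}).
\]
For both $\Phi$ and $\Phi^s$, the second coordinate is the backward difference quotient of the first. Therefore $\Phi^s(t,E)=\sigma\Phi(t-\tau(E),E)$ on the torus. If $E=\sigma e^{-\zeta}$, then $\tau$ extends holomorphically to large $\re\zeta$, and
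\begin{equation}\label{tau}
\tau=\zeta+c+O(|\zeta|e^{-\re\zeta}),
\end{equation}
where the constant $c$ is $O(1)$.

The \emph{separatrix map} is
\[
\mathcal S(t,E)=\big(t+a(t,E)-\tau(E'),\;E'\big),\qquad E'=E+b(t,E).
\]
It is undefined when $E'=0$, and in that case $\Phi(t,E)\in W^s(p)$. If $(t_j,E_j)$ is an orbit of $\mathcal S$ and $\sigma_j=\operatorname{sign}E_j$, then on the torus
\begin{equation}\label{orbit}
f^n\Phi(t_0,E_0)=\sigma_1\cdots\sigma_j\,\Phi(t_j+nh,E_j)\qquad\text{for all }n\text{ and }j .
\end{equation}
So the $j$-th passage along a separatrix takes place around the iterate $-t_j/h$.

\subsection{Invariant curves confine the layer}
Fix a small constant $\eta>0$ and put $\delta_1=\delta h^{-3}$.

\begin{Lemma}\label{kam}
Let $(t_j,E_j)_{j\ge0}$ be an orbit of $\mathcal S$.
\begin{enumerate}
\item If $|E_0|\le\delta_1$, then $|E_j|\le2\delta_1$ as long as the orbit is defined.
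\item If $\delta_1\le|E_0|\le\eta$ and $\Phi(t_0,E_0)$ is periodic, then its exponent is $O(\mu)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $E_*$ be real, with $\delta_1/2\le|E_*|\le2\eta$. We use the coordinates $\theta=t/h$ and $I=(a_0(E)-\tau(E))/h$. By \eqref{tau}, $hE\,dI/dE$ is close to $1$. So the disc $|I-I(E_*)|<2$ corresponds to a region where $E=E_*(1+O(h))$. There, for $|\im\theta|<1$, Lemma \ref{glue} gives $b=O(h^3|E|)$. Hence
\begin{equation}\label{twist}
\mathcal S(\theta,I)=(\theta+I,I)+O(h^2).
\end{equation}
The map $\mathcal S$ is exact, being the composition of $\Gamma$ and a shear. So essential curves meet their images, and Proposition \ref{moser} gives an invariant curve on which $E=E_*(1+O(h))$.

One step of $\mathcal S$ changes $E$ by $O(\delta+\kappa|E|)$. A step across the curve would therefore start in the annulus $|I-I(E_*)|<3/2$, where $\mathcal S$ preserves each side of the curve. So no orbit crosses it. This proves (1), and shows in case (2) that the $E_j$ have constant sign and $\delta_1/2\le|E_j|\le2\eta$.

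In case (2), by \eqref{twist} and Cauchy's estimates, $D\mathcal S$ expands the norm $|d\theta|+|dI|/h$ by at most $1+Ch$. Choose $n$ with $t_j+nh\in[t_0,t_0+h)$. Then $nh\ge t_0-t_j\ge j$. By \eqref{orbit}, $\|Df^n\|\le C_he^{Chj}\le C_he^{Ch^2n}$, where $C_h$ does not depend on $j$.
\end{proof}

\subsection{Exponents away from the separatrices are small}

\begin{Lemma}\label{far}
Let $N=\lceil10/\mu\rceil$. If $|P(z)|\ge\eta/2$, then $\|Df^N(z)\|\le C/h$ in the coordinates $(x,Y)$.
\end{Lemma}

\begin{proof}
By continuity we may assume that $z\ne(\pi,0)$. Lift its orbit with $|y_0|\le\pi$, and write $\Delta\xi_n=\xi_{n+1}-2\xi_n+\xi_{n-1}$. We will find a sequence $\xi_n$ such that, for $0\le n\le N$ and $Z_n=(\xi_n,(\xi_n-\xi_{n-1})/h)$,
\begin{equation}\label{jacobi}
\Delta\xi_n=q_n\xi_n,\qquad q_n=\mu\cos x_n+O(\mu^2),\qquad|Z_n|\asymp|Z_0|\ne0 .
\end{equation}

This is enough. Normalize $|Z_0|=1$. We have $Z_{n+1}=M_nZ_n$, where
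\[
M_n=\begin{pmatrix}1+q_n&h\\q_n/h&1\end{pmatrix}=\mathrm{Id}+O(h),\qquad\det M_n=1,
\]
and $Df(f^nz)=M_n+O(h^3)$. In the frames $(Z_n,hZ_n^\perp/|Z_n|^2)$, the matrix of $M_n$ is triangular, with diagonal entries $1$ and remaining entry $O(h^2)$. These frames have condition number $O(1/h)$. So in them $Df(f^nz)=\mathrm{Id}+O(h^2)$, and a product of $N$ such matrices is bounded. Returning to $(x,Y)$ costs a factor $O(1/h)$.

\textbf{1) Fast rotations.} Suppose that $|y_0|\ge1$. While $1/2\le|y|\le4$, one step changes
\[
y+\frac{\mu\cos(x-y/2)}{2\sin(y/2)}
\]
by $O(\mu^2)$. Hence $y_n=y_0+O(\mu)$ in our range, and $\Delta\cos x_n=-4\sin^2(y_0/2)\cos x_n+O(\mu)$. The sequence $\xi_n=1-\mu\cos x_n/(4\sin^2(y_0/2))$ satisfies \eqref{jacobi}.

\textbf{2) An approximate integral.} Suppose from now on that $|y_0|<1$. Put
\[
\bar y_n=y_n+\tfrac\mu2\sin x_n,\qquad H_n=1-\cos y_n+\tfrac\mu2(2+\cos x_n+\cos x_{n-1}).
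\]
The addition formulas give
\begin{align}
\Delta\bar y_n&=\mu\cos(x_n+\tfrac\mu2\sin x_n)\sin\bar y_n,\label{ybar}\\
H_{n+1}-H_n&=\sin\bar y_n\,\big(2\sin(\tfrac\mu2\sin x_n)-\mu\sin(x_n+\tfrac\mu2\sin x_n)\big).\notag
\end{align}
The last expression is $O(\mu^2|\sin\bar y_n\sin x_n|)$. So $H_n=H_0+O(\mu)$ in our range. It follows that $|y_n|\le2$, that $\bar y_n^2=\bar y_0^2+O(\mu)$, and that $H_n\asymp y_n^2+\mu(1+\cos x_n)$. The increment of $H_n$ is therefore also $O(h^3H_n)$, and $H_n=H_0(1+O(h))$.

If $|y_0|\le10h$, then $H_0/\mu=P(z)+2+O(h)$. Otherwise $H_0\ge4\mu$. So one of the next two cases holds for all $n$ in our range.

\textbf{3) Slow rotations: $H_n\ge(2+\eta/4)\mu$.} Here $1-\cos y_n\asymp H_n$. So $\bar y_n$ has constant sign and $|\bar y_n|\asymp H_0^{1/2}\ge h$. Take $\xi_n=\bar y_n-\bar y_0+\sin\bar y_0$. Then
\[
\xi_n-\sin\bar y_n=O(\bar y_0^2\,|\bar y_n-\bar y_0|)=O(\mu|\bar y_0|).
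\]
Thus $\sin\bar y_n=\xi_n(1+O(\mu))$ and $|Z_n|\asymp H_0^{1/2}$. Now \eqref{ybar} gives \eqref{jacobi}.

\textbf{4) Librations: $H_n\le(2-\eta/4)\mu$.} Here $y_n=O(h)$ and $x_n$ stays away from $2\pi\Z$. So $H_n\asymp y_n^2+h^2\sin^2x_n$. Take $\xi_n=\bar y_n$. Again $\sin\bar y_n=\xi_n(1+O(\mu))$. The vector $Z_n$ equals $(y_n,h\sin x_n)$ up to a relative error $O(h)$, so $|Z_n|^2\asymp H_0>0$. Now \eqref{ybar} gives \eqref{jacobi}.
\end{proof}

\begin{Proposition}\label{layer}
For small $h$, every periodic orbit other than $p$ with exponent larger than $\mu\lambda/9$ contains a point $\pm\Phi(t,E)$ with $0\le t<h$ and $|E|<\delta_1$.
\end{Proposition}

\begin{proof}
By Lemma \ref{far}, an orbit contained in $|P|\ge\eta/2$ has exponent at most $\frac\mu{10}\log(C/h)$. So our orbit has a point with $|P|<\eta/2$. As $\eta$ is small, the pendulum solution through this point enters the domain of the normal form in bounded time. Hence the orbit contains a point $K_h(u,v)$ with $|E(uv)|<\eta$. It is not on $W^s(p)$, so $u\ne0$ and the point has the form $\pm\Phi(t,E)$. By \eqref{shift} we may take $0\le t<h$. By Lemma \ref{kam}(2), $|E|<\delta_1$.
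\end{proof}

\section{The topological entropy of the standard map}

We can now prove the entropy estimates.

\begin{Theorem}\label{entropy}
The topological entropy of $f_\mu$ satisfies the following.
\begin{enumerate}
\item $\htop(f_\mu)=\dfrac{\mu}{\pi^2}\big(W(4\pi^2/\mu)+O(\mu^{1/4}\log(1/\mu))\big)$ as $\mu\to0$.
\item For every $\mu>0$, $\htop(f_\mu)>0$ and $2\mu/\pi-12\le e^{\htop(f_\mu)}\le2\mu/\pi+20$.
\end{enumerate}
\end{Theorem}

For item (1) put
\[
L=\log\frac1{h\delta}=\frac{\pi^2}h+O(\lambda),\qquad\mathcal Z=t_*+\frac h2\Z,\qquad\vartheta(s)=\frac{4e^{-sL}}{hs}.
\]
The solution of $\vartheta(s)=1$ is $s_0=W(4L/h)/L$. Let $M$ be a large constant, to be fixed later, and let $s_\pm=s_0\pm Mh^{1/2}\lambda/L$. Then $s_\pm\sim2h\lambda/\pi^2$ and
\[
hs_\pm=\frac\mu{\pi^2}\big(W(4\pi^2/\mu)+O(Mh^{1/2}\lambda)\big).
\]
So it suffices to prove that $hs_-\le\htop(f)\le hs_+$ for small $h$. We will use that
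\begin{equation}\label{theta}
\vartheta(s_-)\ge e^{Mh^{1/2}\lambda},\qquad\vartheta(s_+)\le e^{-Mh^{1/2}\lambda},
\end{equation}
and that for $s=s_\pm$, $c\in\R$ and $|L'-L|\le1$,
\begin{equation}\label{geo}
\sum_{c'\in\mathcal Z,\ c-c'\ge L'}2e^{-s(c-c')}=\vartheta(s)\,(1+O(h\lambda)).
\end{equation}

\subsection{Passages between long gaps are pinned}
For $|\im t|\le5/4$ and $|E'|\le\eta_0/2$, Lemma \ref{glue}(1) lets us solve $E'=E+b(t,E)$ for $E$. We write $\tilde a(t,E')=a(t,E)$ and $\tilde b(t,E')=b(t,E)$. For $|\im t|\le1$ and $|E'|\le\eta_0/4$, the first derivatives of $\tilde a$ are bounded and those of $\tilde b$ are $o(1)$. By Lemma \ref{glue}(2),
\begin{equation}\label{btilde}
\tilde b(t,E')=\delta\sin\frac{2\pi(t-t_*)}h+O(\kappa|E'|+h^2\delta),\qquad|\im t|\le2h .
\end{equation}

Let $|\im t|,|\im t'|\le1$, $\re(t-t')\ge1/h$ and $\sigma=\pm1$. With $E'=\sigma e^{-\zeta}$, the equation $t'=t+\tilde a(t,E')-\tau(E')$ reads, by \eqref{tau},
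\[
\zeta+c-\tilde a(t,0)+O(|\zeta|e^{-\re\zeta})=t-t'.
\]
By Rouch\'e's theorem it has exactly one solution with $\zeta=t-t'+O(1)$. We denote the corresponding $E'$ by $\mathcal E_\sigma(t,t')$. This function is holomorphic, real for real arguments, and
\begin{equation}\label{cross}
|\mathcal E_\sigma|\asymp|\partial_{t'}\mathcal E_\sigma|\asymp e^{-\re(t-t')},\qquad|\partial_t\mathcal E_\sigma|\le C|\mathcal E_\sigma| .
\end{equation}
We call $t_{j-1}-t_j$ a \emph{gap}. The orbits of $\mathcal S$ with all gaps at least $1/h$ are exactly the real solutions, with such gaps, of
\begin{equation}\label{system}
E_{j+1}=\mathcal E_{\sigma_{j+1}}(t_j,t_{j+1}),\qquad E_{j+1}-E_j=\tilde b(t_j,E_{j+1}),\qquad j\ge0 .
\end{equation}

A gap is \emph{long} if it is at least $L$, and \emph{short} otherwise. By \eqref{tau}, an orbit with $|E_j|\le2\delta_1$ has all gaps at least $L-5\lambda$. If both gaps next to $t_j$ are long, then $E_j$ and $E_{j+1}$ are $O(h\delta)$, and \eqref{btilde} gives
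\begin{equation}\label{pin}
\operatorname{dist}(t_j,\mathcal Z)=O(h^2).
\end{equation}

A \emph{block} consists of real numbers $c_0>\dots>c_m$ and signs $\sigma_1,\dots,\sigma_m$, of one of two types:
\begin{itemize}
\item a \emph{long block} has $m\ge1$, all $c_{j-1}-c_j\ge L-1$, and $c_1,\dots,c_{m-1}\in\mathcal Z$;
\item a \emph{short block} has $m=1$ and $L-6\lambda\le c_0-c_1\le L+1$.
\end{itemize}
Its \emph{length} is $l=c_0-c_m$.

\begin{Lemma}\label{block}
Fix a block. For $t_0\in c_0+\D$ and $t_m\in c_m+\D$, the equations \eqref{system} with $0\le j<m$ have exactly one solution with $|t_j-c_j|\le h/10$ for $0<j<m$. It is holomorphic in $(t_0,t_m)$ and real for real data. It satisfies $|E_j|\le1$ for $0\le j\le m$, and
\[
|\partial E_0/\partial t_m|\ge e^{-2l}.
\]
\end{Lemma}

\begin{proof}
The unknowns are $t_1,\dots,t_{m-1}$. For $|t_j-c_j|\le h/5$, by \eqref{btilde} and \eqref{cross}, the equations with $0<j<m$ take the form
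\[
t_j=c_j+\frac h{2\pi}\arcsin\varrho_j(t_{j-1},t_j,t_{j+1}),
\]
where $\varrho_j$ is holomorphic and $O(h)$. The right side is $c_j+O(h^2)$. On $|t_j-c_j|\le h/10$ its derivatives in the unknowns are $O(h)$, by Cauchy's estimates. So it defines a contraction in the supremum norm, uniformly in $m$. This gives all the assertions except the last inequality.

Put $\xi_j=\partial t_j/\partial t_m$, so that $\xi_0=0$ and $\xi_m=1$. Differentiating \eqref{system} and using \eqref{cross}, we get
\[
|\xi_{j+1}|\le Ce^{c_j-c_{j+1}}\max(|\xi_j|,|\xi_{j-1}|)\quad(0<j<m),\qquad
\Big|\frac{\partial E_0}{\partial t_m}\Big|\asymp e^{-(c_0-c_1)}|\xi_1| .
\]
Hence $|\partial E_0/\partial t_m|\ge C^{-m}e^{-l}\ge e^{-2l}$.
\end{proof}

\subsection{The lower bound}
Let $s=s_-$. By \eqref{theta} and \eqref{geo} there is a finite set $\mathcal D\subset\frac h2\Z\cap[L,\infty)$ with $\sum_{d\in\mathcal D}2e^{-sd}\ge1$. Given a large number $T$, consider the words $(d_1,\sigma_1),\dots,(d_m,\sigma_m)$ in the alphabet $\mathcal D\times\{\pm1\}$ that stop as soon as $\sum d_j\ge T$. None of them is a prefix of another. If letters are drawn independently with probabilities proportional to $e^{-sd}$, each of these words has probability at most $e^{-sT}$. So there are at least $e^{sT}$ of them.

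Fix $c_0\in\mathcal Z\cap[0,h)$. A word defines a long block with $c_j=c_{j-1}-d_j$. Lemma \ref{block}, with $t_0=c_0$ and $t_m=c_m$, gives a point $z=\Phi(t_0,E_0)$. We show that different words give separated points.

Let two words first differ at the index $j$, and use primes for the second. We may assume that $c_j\ge c_j'$. Choose $n$ with $t=t_j+nh\in[0,h)$, and put $t'=t_j'+nh\le2h$. By \eqref{orbit}, up to a common sign,
\[
f^nz=\sigma_j\Phi(t,E_j),\qquad f^nz'=\sigma_j'\Phi(t',E_j').
\]

Suppose that $t'\ge-1$. If $\sigma_j\ne\sigma'_j$, the two points have $Y$-coordinates of opposite signs and bounded away from $0$. If $\sigma_j=\sigma_j'$, then $c_j-c_j'\ge h/2$ and $t-t'\ge3h/10$, and $\Phi$ is uniformly bi-Lipschitz on $[-1,1]\times[-\eta,\eta]$.

Suppose that $t'<-1$. The words agree before $j$, so $t'\ge t_j'-t_j\ge L-\tau(E_j')-2$. Thus the argument $we^{-\Omega t'}$ in \eqref{Phi} is $o(1)$. The $x$-coordinate of $\Phi(t',E_j')$ is therefore $4\arctan e^{t'}+o(1)$, which is less than $3/2$ in modulus. That of $\Phi(t,E_j)$ is $\pi+o(1)$.

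In every case the distance from $f^nz$ to $f^nz'$ exceeds some $\epsilon>0$ independent of $T$. Also $0\le n\le(T+\max\mathcal D+1)/h$. Letting $T\to\infty$ gives $\htop(f)\ge hs_-$.

\subsection{The upper bound}
Let $s=s_+$, and suppose that $hs<\chi<\htop(f)$ for some $\chi$. Since $hs\sim2\mu\lambda/\pi^2$, we have $\chi>\mu\lambda/9$.

\textbf{1) An arc in the layer.} Take $\Lambda$ and $\epsilon$ from Corollary \ref{arc}. By Proposition \ref{layer}, after replacing $\Lambda$ by $-\Lambda$ if necessary, the periodic orbit contains a point $z=\Phi(t,E)$ with $0\le t<h$ and $|E|<\delta_1$. Its unstable manifold is analytic. So there is a holomorphic map
\[
\gamma=(\gamma_1,\gamma_2):\D\to\{|t|<1/4,\ |E|<\delta_1\},
\]
real on the real axis, such that $\Phi\gamma([-\frac14,\frac14])$ is an arc of $W^u(z)$ around $z$. For large $n$ this arc contains an $(n,\epsilon)$-separated set $\mathcal X_n\subset\Lambda$ with at least $e^{\chi n}$ points.

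To a point $\Phi\gamma(\zeta)\in\mathcal X_n$ we associate the orbit $(t_j,E_j)=\mathcal S^j\gamma(\zeta)$. It is defined for all $j\ge0$, because $\Lambda$ misses $W^s(p)$, and $|E_j|\le2\delta_1$ by Lemma \ref{kam}. A very large gap brings the orbit of $f$ very close to $p$. So all gaps are bounded by a number $L_\Lambda$ independent of $n$.

\textbf{2) The code of an orbit.} Let $k$ be the first index with $t_k\le-nh$. Mark the indices $0$ and $k$, and both ends of each short gap between them. For a marked $j$, let $c_j$ be a point of $\frac12\Z$ nearest to $t_j$; in particular $c_0=0$. For an unmarked $j<k$, let $c_j$ be the point of $\mathcal Z$ nearest to $t_j$. By \eqref{pin}, $|t_j-c_j|\le h/10$ in this case.

Two consecutive marked indices enclose either one short gap or a maximal run of long gaps. The $c_j$ and $\sigma_j$ between them form a short or a long block, respectively. The \emph{code} of the point is the resulting sequence of blocks. In a code, no two long blocks are adjacent, and the lengths add up to at most $nh+L_\Lambda+1$.

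\textbf{3) The number of points with a given code.} Let $0=j_0<\dots<j_r=k$ be the marked indices, and let $l_1,\dots,l_r$ be the lengths of the blocks. Put $z_0=\zeta$ and $z_{i+1}=t_{j_i}-c_{j_i}$. All these numbers have modulus at most $1/4$. Lemma \ref{block} expresses the first and last energies of the $i$-th block as holomorphic functions $A_i,B_i$ of $(z_i,z_{i+1})\in\D^2$. The vector $(z_0,\dots,z_{r+1})$ satisfies
\begin{gather*}
z_1-\gamma_1(z_0)=0,\qquad A_1(z_1,z_2)-\gamma_2(z_0)=0,\\
A_i(z_i,z_{i+1})-B_{i-1}(z_{i-1},z_i)=0\quad(2\le i\le r).
\end{gather*}
This system meets the hypotheses of Proposition \ref{count}, with $\ell_1=1$ and $\ell_{i+1}=2l_i$.

Suppose that two points have the same code and that their vectors are $\epsilon'$-close. By Lemma \ref{block} and Cauchy's estimates, all their $t_j$ and $E_j$ with $j\le k$ differ by $O(\epsilon')$. For each $0\le i\le n$ there is $j\le k$ with $|t_j+ih|\le L_\Lambda$. By \eqref{orbit} and the uniform continuity of $\Phi$ on compact sets, the two points are not $(n,\epsilon)$-separated if $\epsilon'$ is small. This choice of $\epsilon'$ does not depend on $n$ or on the code.

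Proposition \ref{count} now shows that at most $C'\prod_i(Cl_i)$ points of $\mathcal X_n$ have the given code. Here $C$ is absolute and $C'$ does not depend on $n$. Give a block of length $l$ the \emph{weight} $Cle^{-sl}$, and give a code the product of the weights of its blocks. Then, with $C''$ independent of $n$,
\begin{equation}\label{total}
e^{\chi n}\le C''e^{shn}\sum_{\text{codes}}\text{weight}.
\end{equation}

\textbf{4) The sum of the weights is finite.} The constants below do not depend on $M$, provided that $h$ is small in terms of $M$. By \eqref{theta}, $e^{-sL}\le hs$.

There are $O(\lambda)$ short blocks that start at a given point and end in $\frac12\Z$. Each has weight $O(Lhs)=O(h\lambda)$. Their total weight is at most
\[
U_{\mathrm{short}}=Ch\lambda^2 .
\]

Now consider the long blocks with $m$ gaps that start at a given point and end in $\frac12\Z$. We sum successively over $d_j=c_{j-1}-c_j$ and $\sigma_j$. For $j<m$, by \eqref{theta} and \eqref{geo}, the sum of $e^{-sd_j}$ is at most $\nu=e^{-Mh^{1/2}\lambda/2}$. For $j=m$ it is at most $Ce^{-sL}/s\le Ch$. Inserting a factor $d_j$ in one of these sums multiplies the bound by $O(L+1/s)=O(1/h)$. Since $l=\sum d_j$, the total weight of all such long blocks is at most
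\[
U_{\mathrm{long}}=C\sum_{m\ge1}m\nu^{m-1}=\frac C{(1-\nu)^2}\le\frac C{M^2h\lambda^2}.
\]

Fix $M$ so large that $U_{\mathrm{short}}(1+U_{\mathrm{long}})\le1/2$ for small $h$. Long blocks are never adjacent in a code, so the sum in \eqref{total} is at most
\[
(1+U_{\mathrm{long}})\sum_{i\ge0}\big(U_{\mathrm{short}}(1+U_{\mathrm{long}})\big)^i\le2(1+U_{\mathrm{long}}).
\]
This bound does not depend on $n$. Hence $\chi\le hs$, a contradiction. Item (1) of Theorem \ref{entropy} is proved.

\subsection{Bounds valid for every parameter}
Let $\mu>0$ be arbitrary. By Theorem \ref{transverse} and the Birkhoff--Smale theorem, $f$ has a horseshoe, so $\htop(f)>0$. If we choose a real representative of each $x_n$, the orbits on the torus are the solutions of
\begin{equation}\label{torus}
\mu\sin x_n-2\pi k_n=x_{n+1}-2x_n+x_{n-1},\qquad k_n\in\Z .
\end{equation}

For the lower bound we use the usual anti-integrable coding \cite{AA}, and may assume that $\mu>6\pi$. For each $n$ choose one of the intervals $[-\frac\pi2,\frac\pi2]$ and $[\frac\pi2,\frac{3\pi}2]$, and an integer $k_n$ with $2\pi|k_n|\le\mu-5\pi$. There are at least $2\mu/\pi-12$ choices. When each $x_n$ lies in its interval, the right side of \eqref{torus} is at most $4\pi$ in modulus. Inverting the sine gives a continuous self map of the product of the intervals. It has a fixed point, which solves \eqref{torus}.

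Every such solution has $|\sin x_n|\le1-\pi/\mu$, so it stays away from the endpoints of the intervals. The choices are therefore continuous functions of the orbit on the torus. Thus a compact invariant set of $f$ factors onto a full shift with at least $2\mu/\pi-12$ symbols.

For the upper bound, suppose first that $\mu\ge34$. Represent a fixed point of $f^N$ by a solution of \eqref{torus} with $n\in\Z/N\Z$ and $\sigma_nx_n\in[0,\pi]$, where $\sigma_n=\pm1$. Then $-4\pi\le2\pi\sigma_nk_n\le\mu+4\pi$. So there are at most $(\mu/\pi+10)^N$ sequences $(\sigma_n,k_n)$. Fix one, and let $\sigma_nx_n$ range over the rectangle
\[
-\pi/2\le\re x\le3\pi/2,\qquad|\im x|\le2 .
\]
On its vertical sides $\sin x\le-1$, and on its horizontal sides $|\sin x|>3$. So when $x_n$ is on the boundary, the left side of \eqref{torus} has modulus at least $\mu-4\pi>21$. The right side has modulus less than $21$. The left side has two zeros in the rectangle, counting multiplicity. By Rouch\'e's theorem in $N$ variables, \eqref{torus} has at most $2^N$ solutions in the product of the rectangles. Hence $\#\operatorname{Fix}f^N\le(2\mu/\pi+20)^N$, and Proposition \ref{katok} gives the bound.

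If $\mu<34$, we use that $\|Df\|\le\mu+3$ for the maximum norm in the coordinates $(x_{n-1},x_n)$. Ruelle's inequality and the variational principle give $e^{\htop(f)}\le\mu+3\le2\mu/\pi+20$. This completes the proof of Theorem \ref{entropy}.

\begin{Corollary}\label{whole}
There is $C$ such that, for all $\mu>0$,
\[
C^{-1}\le\frac{\htop(f_\mu)}{\log(1+\mu)\log(2+1/\mu)}\le C .
\]
\end{Corollary}

\begin{proof}
Theorem \ref{entropy} covers small and large $\mu$, and bounds the entropy above on compact intervals. Every $f_\mu$ has a horseshoe, and horseshoes persist under perturbation. So the entropy is also bounded away from zero on compact subintervals of $(0,\infty)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} S. B. Angenent, \emph{Monotone recurrence relations, their Birkhoff orbits and topological entropy}, Ergodic Theory Dynam. Systems \textbf{10} (1990), 15--41.

\bibitem{AA} S. Aubry and G. Abramovici, \emph{Chaotic trajectories in the standard map. The concept of anti-integrability}, Physica D \textbf{43} (1990), 199--219.

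\bibitem{BGM} I. Baldom\'a, D. Gil-Rams and P. Mart\'in, \emph{Splitting of separatrices in generalized standard maps}, arXiv:2611.19842.

\bibitem{BH} P. Boyland and G. R. Hall, \emph{Invariant circles and the order structure of periodic orbits in monotone twist maps}, Topology \textbf{26} (1987), 21--35.

\bibitem{Ch} B. V. Chirikov, \emph{A universal instability of many-dimensional oscillator systems}, Phys. Rep. \textbf{52} (1979), 263--379.

\bibitem{CR} R. C. Churchill and D. L. Rod, \emph{Pathology in dynamical systems III: Analytic Hamiltonians}, J. Differential Equations \textbf{37} (1980), 23--38.

\bibitem{Du} P. Duarte, \emph{Plenty of elliptic islands for the standard family of area preserving maps}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{11} (1994), 359--409.

\bibitem{FS} E. Fontich and C. Sim\'o, \emph{The splitting of separatrices for analytic diffeomorphisms}, Ergodic Theory Dynam. Systems \textbf{10} (1990), 295--318.

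\bibitem{Ge} V. G. Gelfreich, \emph{A proof of the exponentially small transversality of the separatrices for the standard map}, Comm. Math. Phys. \textbf{201} (1999), 155--216.

\bibitem{Gr} M. Gromov, \emph{On the entropy of holomorphic maps}, Enseign. Math. \textbf{49} (2003), 217--235.

\bibitem{Ka} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES \textbf{51} (1980), 137--173.

\bibitem{KH} A. Katok and B. Hasselblatt, \emph{Introduction to the Modern Theory of Dynamical Systems}, with a supplement by A. Katok and L. Mendoza, Cambridge University Press, 1995.

\bibitem{Kn} O. Knill, \emph{Topological entropy of standard type monotone twist maps}, Trans. Amer. Math. Soc. \textbf{348} (1996), 2999--3013.

\bibitem{Ol} F. Oliveira, \emph{Positive topological entropy for the Standard Map}, arXiv:2404.02209.

\bibitem{OC} F. Oliveira and G. Contreras, \emph{No elliptic points from fixed prime ends}, arXiv:2205.14768.

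\bibitem{OA} OpenAI, \emph{Positive metric entropy for the standard map at large parameters}, preprint, September 2026, github.com/openai/math.

\bibitem{SM} C. L. Siegel and J. K. Moser, \emph{Lectures on Celestial Mechanics}, Springer, 1971.

\bibitem{Sl1} S. Slijep\v{c}evi\'c, \emph{A new measure of instability and topological entropy of area-preserving twist diffeomorphisms}, arXiv:1703.01815.

\bibitem{Sl2} S. Slijep\v{c}evi\'c, \emph{Positivity of metric entropy of the standard map at large parameters}, arXiv:2611.09361.

\bibitem{Tr} D. Treschev, \emph{Width of stochastic layers in near-integrable two-dimensional symplectic maps}, Physica D \textbf{116} (1998), 21--43.

\bibitem{Us} S. Ushiki, \emph{Sur les liaisons-cols des syst\`emes dynamiques analytiques}, C. R. Acad. Sci. Paris S\'er. A \textbf{291} (1980), 447--449.

\bibitem{Yo} Y. Yomdin, \emph{Local complexity growth for iterations of real analytic mappings and semicontinuity moduli of the entropy}, Ergodic Theory Dynam. Systems \textbf{11} (1991), 583--602.

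\end{thebibliography}

\end{document}
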